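\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{oss}[defin]{Remark}
\theoremstyle{plain}
\newtheorem{prop}[defin]{Proposition}
\newtheorem{teo}[defin]{Theorem}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}

\begin{document}

\begin{center}
{\large \textbf{A BORDISM CRITERION FOR GEOMETRICALLY\\ BOUNDING HYPERBOLIC MANIFOLDS}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent ABSTRACT: Let $G$ be the group of $k$-points of an admissible orthogonal group of signature $(n+1,1)$, with $k\neq\Q$. We prove that a closed hyperbolic $n$-manifold is the geodesic boundary of a compact hyperbolic manifold with holonomy in $G$ if and only if it is null-bordant together with its holonomy and its stable tangent bundle. In particular, a closed orientable $3$-manifold covering the right-angled dodecahedral orbifold bounds geometrically if and only if its $\eta$-invariant is an integer. The same construction places every torsion-free convex cocompact subgroup of $G$ in a cocompact lattice.

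\section{Introduction}
Long and Reid \cite{LR1} asked which closed hyperbolic manifolds are totally geodesic boundaries.

\begin{defin}
A closed oriented hyperbolic $n$-manifold \emph{bounds geometrically} if it is the totally geodesic boundary of a compact oriented hyperbolic $(n+1)$-manifold.
\end{defin}

They showed that a $3$-manifold with this property has integral $\eta$-invariant. In higher dimensions ordinary cobordism already gives obstructions, by work of Chen \cite{Chen}. On the positive side there are many examples, closed \cite{RT,LR2,KMT,CK,FKR} and cusped \cite{Sl}. They come from explicit polytopes, or from a fixed-point-free involution which is used to close up a second boundary component. General theorems are known for the weaker property of \emph{embedding} geodesically \cite{KRS,KRiS}. Here we give a necessary and sufficient condition for bounding, in every dimension, among quasi-arithmetic manifolds.

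Let $k\subset\R$ be a totally real number field other than $\Q$. Let $q$ be a quadratic form over $k$ of signature $(d,1)$, with $d=n+1\geq 3$, whose other Galois conjugates are positive definite. We denote by $G$ either the group $\mathrm{O}^+(q,k)$ of $k$-rational isometries of $\HH^d$ or its orientation-preserving subgroup $\mathrm{SO}^+(q,k)$. A \emph{$G$-manifold} is a $d$-manifold with an atlas of charts in $\HH^d$ whose transition maps lie in $G$.

A flat $G$-bundle over a manifold $X$ has an associated bundle with fibre $\HH^d$. This has a section, unique up to homotopy, and we write $E$ for the pull-back of the vertical tangent bundle.

\begin{defin}
A \emph{formal structure} on a compact manifold $X$ of dimension at most $d$ is a flat $G$-bundle together with a stable isomorphism between $TX\oplus\R^{d-\dim X}$ and $E$. We denote by $\Omega_n(G)$ the bordism group of closed $n$-manifolds with a formal structure.
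\end{defin}

Nothing is required of the holonomy of a formal structure, which need be neither discrete nor faithful. Thus $\Omega_n(G)$ is a purely topological object, a twisted framed bordism group of the discrete group $G$. A $G$-manifold has a tautological formal structure, and so does any cooriented hypersurface in it.

Now let $q=f\oplus\langle a\rangle$, and let $M=\HH^n/\Delta$ be a closed hyperbolic manifold with $\Delta<G\cap \mathrm{O}(f)$, or a finite disjoint union of such manifolds. Then $\HH^d/\Delta\cong M\times\R$ is a $G$-manifold, so $M$ has a class $[M]\in\Omega_n(G)$. We say that $M$ \emph{bounds over $G$} if it is the geodesic boundary of a compact $G$-manifold which agrees with $M\times[0,\varepsilon)$ near the boundary. Our main result is the following.

\begin{teo}\label{main}
The manifold $M$ bounds over $G$ if and only if $[M]=0$ in $\Omega_n(G)$.
\end{teo}

The theorem applies to all closed arithmetic manifolds of even dimension $n\geq4$, and to the mod $2$ homology cover of any arithmetic manifold of simplest type with $k\ne\Q$ (see \cite{KRS}). It does not assume arithmeticity, so it also applies to the closed manifolds of Agol and Belolipetsky--Thomson \cite{BT}. The proof closes up arbitrary convex cocompact ends, and gives a second result.

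\begin{teo}\label{lattice}
Let $\Delta<G$ be torsion-free and convex cocompact. Every compact subset of $\HH^d/\Delta$ embeds in a closed $G$-manifold. In particular $\Delta$ lies in a cocompact lattice contained in $G$, and every $M$ as above embeds geodesically in a closed hyperbolic $(n+1)$-manifold.
\end{teo}

The last assertion was known for arithmetic manifolds and gluings of arithmetic pieces \cite{KRS,KRiS}. For $d=3$, Brooks \cite{Br} obtained cocompact extensions of convex cocompact groups after a small deformation.

When $n=3$ the criterion can be evaluated, and it yields converses to the theorem of Long and Reid.

\begin{teo}\label{dodeca}
Let $M$ be a closed oriented hyperbolic $3$-manifold whose fundamental group lies in the reflection group of the right-angled dodecahedron. Then $M$ bounds geometrically if and only if $\eta(M)\in\Z$.
\end{teo}

An orientable manifold obtained by colouring the dodecahedron has an orientation-reversing isometry, so $\eta=0$ and it bounds. This includes the orientable small cover, made of $8$ dodecahedra; the examples of \cite{KMT} need at least $16$. It also includes the rational homology spheres of \cite[Section 7]{FKR}. Hence arithmetic rational homology spheres can bound \emph{orientable} hyperbolic $4$-manifolds, a point left open by Ferrari, Kolpakov and Reid.

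\begin{teo}\label{virtual}
Every orientable arithmetic hyperbolic $3$-manifold of simplest type with $k\neq\Q$ has a finite cover $M_*$ with the following property. A finite cover $M$ of $M_*$ has $\eta(M)\in\Z$ if and only if the union of eight equally oriented copies of $M$ bounds geometrically.
\end{teo}

We do not treat $k=\Q$ or cusped manifolds. Nor do we know whether $[M]$ obstructs fillings whose holonomy is not in $G$.

In Section \ref{blocks} we cut from arithmetic manifolds a family of convex blocks crossed by many distant walls. In Section \ref{ambient} we decompose a null-bordism into immersed pieces, positive and negative, and use the blocks to turn these into hyperbolic pieces. The walls force the negative pieces to embed in closed manifolds, so that we can trade them for their complements. In Section \ref{three} we deal with $3$-manifolds.

The use of arithmetic pieces to hyperbolize a manifold goes back to Charney and Davis \cite{CD}; see \cite{BRR} for a stably tangential version. We also borrow from the canonical completion of Haglund and Wise \cite{HW}, the combination theorem of Baker and Cooper \cite{BC}, the plugs of Wilson \cite{Wi}, and the work of Po\'enaru \cite{Po} and Wells \cite{We} on immersions.

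\section{Hyperbolic blocks from families of balls}\label{blocks}

\subsection{Embedding in closed manifolds}
By an \emph{arithmetic lattice} we mean a torsion-free subgroup of $G$ commensurable with the integral points of $\mathrm{O}(q)$. Since $k\neq\Q$, it is cocompact. A hyperplane is \emph{rational} if it is orthogonal to a $k$-vector, and a round ball in $S^n=\partial\HH^d$ is rational if it is cut off by such a hyperplane. Rational hyperplanes are dense, and their stabilizers in an arithmetic lattice act cocompactly on them.

\begin{teo}[Bergeron--Haglund--Wise \cite{BHW}, Minasyan {\cite[Theorem 1.1]{Mi}}]\label{sep}
In an arithmetic lattice $\Lambda$, every product of finitely many convex cocompact subgroups is closed in the profinite topology.
\end{teo}

By Scott's criterion \cite{Sc}, if $\Delta<\Lambda$ is convex cocompact, then every compact subset of $\HH^d/\Delta$ embeds in a closed $G$-manifold. We need a refinement.

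\begin{prop}\label{refine}
Let $\Delta<\Lambda$ act cocompactly on a closed convex set $C$. Let $\mathcal F$ be a finite union of $\Delta$-orbits of rational hyperplanes, and let $R>0$. There is a lattice $\Gamma$ with $\Delta<\Gamma<\Lambda$ such that, for $\gamma\in\Gamma$ and $H,H'\in\mathcal F$:
\begin{enumerate}
\item $C/\Delta$ embeds in $\HH^d/\Gamma$;
\item if $\gamma H$ meets $C$, then $\gamma H=\delta H$ for some $\delta\in\Delta$;
\item if $\mathrm{dist}(H,\gamma H')\leq R$, then $\gamma H'=\lambda\delta H'$ for some $\delta\in\Delta$ and some $\lambda\in\Lambda$ preserving $H$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $\Lambda_H$ for the stabilizer of $H$, and put $\Lambda_C=\Delta$. Let $A,A'$ range over $C$ and representatives of the orbits in $\mathcal F$. By cocompactness, the elements $g\in\Lambda$ with $\mathrm{dist}(A,gA')\leq R$ form finitely many double cosets $\Lambda_Ag\Lambda_{A'}$. By Theorem \ref{sep} there is a normal subgroup $\Lambda'$ of finite index such that those double cosets which miss $\Lambda_A\Delta\Lambda_{A'}$ also miss $\Lambda_A\Delta\Lambda_{A'}\Lambda'$. Put $\Gamma=\Delta\Lambda'$. If $\gamma\in\Gamma$ and $\mathrm{dist}(A,\gamma A')\leq R$, then $\gamma\in\Lambda_A\Delta\Lambda_{A'}$. This gives all three assertions.
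\end{proof}

The next criterion recognizes pieces of convex cocompact manifolds inside incomplete ones.

\begin{prop}\label{convex}
For every $\kappa$ there is $R_0(\kappa)\geq3$ with the following property. Let $A$ be a compact subset of a hyperbolic manifold $Z$. Suppose that for each $x\in A$ the exponential map defines a local isometry from the hyperbolic ball of radius $R_0$ to $Z$, and that the preimage of $A$ in this ball is a union of at most $\kappa$ convex sets. Then each component of the closed $1$-neighbourhood of $A$ has convex cocompact holonomy group $\Delta$, and embeds in $\HH^d/\Delta$.
\end{prop}

\begin{proof}
Let $U$ be a component of the preimage of that neighbourhood in the universal cover of $Z$. It is locally a finite union of closed convex sets, and its path metric is proper and cocompact.

Consider a shortest path in $U$ of length $\ell\leq R_0-3$. It lies in one of the given balls, on which the developing map is injective. There it is covered by the $1$-neighbourhoods of $\kappa$ convex sets. These neighbourhoods are convex, so the path is geodesic between its first and last visit to each of them. It is therefore a concatenation of at most $\kappa$ segments, each lying in one neighbourhood. Let $\sigma$ be the longest one, and let it lie within distance $1$ of the convex set $A_0$.

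Close up the path with a geodesic of length $\ell'$. The resulting polygon is $D$-thin, with $D=D(\kappa)$. So $\sigma$ is covered by at most $\kappa$ intervals, each within distance $D$ of one other side. The interval near the closing side has length at most $\ell'+2D$. The others have length at most a constant $c(D)$. Otherwise some point of $\sigma$ far from its ends would lie within $1/2$ of both $A_0$ and another segment, and we could shorten the path inside $U$. Hence
$$\ell'\geq \ell/\kappa-2D-\kappa\, c(D).$$

By the local-to-global principle for quasi-geodesics \cite[Chapter 3]{CDP}, for large $R_0$ all shortest paths in $U$ develop to quasi-geodesics with constants depending only on $\kappa$. So the developing map embeds $U$ quasi-isometrically, and $\Delta$ is convex cocompact. Two points of $U$ with the same image are a bounded distance apart. For large $R_0$ they lie in one of the balls, and so they coincide.
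\end{proof}

\subsection{Blocks}
Let $J$ be a finite set of \emph{labels}, each having one of the \emph{colours} $1,\dots,L$.

\begin{defin}\label{block}
A \emph{block} is a $G$-manifold $Z$, possibly disconnected and incomplete, with functions $\tau_j\colon Z\to\{0,\frac12,1,\frac32,\dots\}$ and integers $m_j\geq0$, for $j\in J$, such that:
\begin{enumerate}
\item near a point where $\tau_j$ is an integer, it is constant;
\item near a point where $\tau_j=\ell+\frac12$, it equals $\ell+\frac12$ on a rational hyperplane, $\ell$ on one side of it and $\ell+1$ on the other;
\item the \emph{core} $P=\{\tau_j\leq m_j+\frac12\text{ for all }j\}$ is compact.
\end{enumerate}
Only the germ of $Z$ along $P$ matters, and we often write $P$ for the block.
\end{defin}

The core is locally an intersection of half-spaces. So each of its components has the form $P_0=C/\Delta$ with $C\subset\HH^d$ closed and convex, possibly with empty interior. A \emph{wall} of $P_0$ is a pair $(j,H)$, where $H$ is the hyperplane given by condition 2 at some point of $C$. The function $\tau_j$ is constant on $C\cap H$, and its value is the \emph{level} of the wall.

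\begin{defin}\label{separated}
A block is \emph{$R$-separated} if, for each component $C/\Delta$ of the core:
\begin{enumerate}
\item $\Delta$ lies in an arithmetic lattice;
\item the hyperplanes of two distinct walls of the same colour are disjoint, and are more than $R$ apart if both levels exceed $1$.
\end{enumerate}
\end{defin}

In this case Proposition \ref{refine}(3) gives a lattice $\Gamma(P_0)\supset\Delta$ such that the $\Gamma(P_0)$-translates of the walls have well-defined levels and still satisfy condition 2. We call such a lattice \emph{adapted}.

\subsection{Thickening a facet}\label{thick}
Fix an integer $m\geq1$, an $R$-separated block, and a label $j$ with $m_j=0$. We call $P\cap\{\tau_j=\frac12\}$ the \emph{$j$-facet}. Let $F=C_F/\Delta_F$ be one of its components, lying in the component $P_0$ of the core and in the hyperplane $H$. A label $i\ne j$ is \emph{active} if $\tau_i$ is positive somewhere on $F$.

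Apply Proposition \ref{refine} to $C_F$ and to the hyperplanes of the walls meeting $C_F$, to get a lattice $\Gamma$ with $\Delta_F<\Gamma<\Gamma(P_0)$. Any smaller lattice containing $\Delta_F$ would serve as well. A neighbourhood of $F$ embeds in $Y=\HH^d/\Gamma$. The walls meeting $C_F$ project to closed embedded hypersurfaces of $Y$, each with a label and a level, and those of one colour are disjoint. Near $F$ these hypersurfaces are exactly the original walls. Since $\Delta_F$ preserves $H$, distinct $\Gamma$-translates of $H$ are more than $R$ apart.

For each active label $i$, take copies of $Y$ numbered $0,\dots,m_i+1$. For each $\ell$, cut the copies $\ell$ and $\ell+1$ along the hypersurface of label $i$ and level $\ell+\frac12$, and reglue them crosswise. The result is a finite cover of $Y$, on which the number of the copy defines a function $\tau_i$ as in Definition \ref{block}. Let $\widehat Y$ be the fibre product of these covers, and set $\tau_i=0$ on it for the labels $i\neq j$ that are not active. A neighbourhood of $F$ lifts to $\widehat Y$ so as to preserve all $\tau_i$ with $i\neq j$.

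Let $\widehat P\subset\widehat Y$ be the compact set where $\tau_i\leq m_i+\frac12$ for all $i\ne j$. Then $F$ is a component of the intersection of $\widehat P$ with the hypersurface covered by the translates of $H$. Cut a small neighbourhood of $\widehat P$ along this hypersurface near $F$ only. We call the result a \emph{layer}. It contains two copies of $F$: the \emph{bottom}, adjacent to the side where $\tau_j$ was $1$, and the \emph{top}.

Glue $m$ layers in a row, top to bottom. Remove the side $\tau_j=1$ of $Z$ near $F$, attach there the bottom of the first layer, and add a collar beyond the top of the last. Put $\tau_j=\ell$ on the $\ell$-th layer and $\tau_j=m+1$ on the collar. To \emph{thicken} the $j$-facet is to do this for all its components, and to set $m_j=m$.

\begin{prop}\label{thicken}
Suppose that $m_j=0$ for all labels of colour $s$ in an $R$-separated block. Thickening all facets of colour $s$ gives an $R$-separated block.
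\end{prop}

\begin{proof}
These facets are disjoint, so they can be thickened simultaneously. Along each copy of $F$ the functions $\tau_i$, $i\neq j$, have their original germs, so we obtain a block. The component $P_0$ and all layers built from it map to $\HH^d/\Gamma(P_0)$ by a local isometry, which respects the labels and levels of walls of colour other than $s$. This proves condition 1 of Definition \ref{separated}, and condition 2 for those colours.

Take two distinct walls of colour $s$, and join them by a geodesic segment in the universal cover of the new core. The segment meets walls of colour $s$ with hyperplanes $H_0,\dots,H_p$, in this order, each at a single point. Between consecutive ones it runs in the old core or in a single layer. In the first case the two hyperplanes are disjoint by hypothesis. In the second they are more than $R$ apart, being distinct $\Gamma$-translates of $H$. So the hyperplanes $H_0,\dots,H_p$ are nested, and $H_0$ misses $H_p$. If the level of $H_0$ exceeds $1$, the segment starts in a layer, and $\mathrm{dist}(H_0,H_p)\geq\mathrm{dist}(H_0,H_1)>R$.
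\end{proof}

\subsection{Families of blocks}\label{families}
Let $\rho\colon\pi\to G$ be a homomorphism. Suppose that $\pi$ acts freely on a set of labels, preserving colours, and that each label $j$ carries a rational open ball $B_j\subset S^n$ with $B_{gj}=\rho(g)B_j$. Let $\mathcal A$ be a family of finite sets of labels, on which $\pi$ acts freely with finitely many orbits. Assume that the balls of each $J\in\mathcal A$ cover $S^n$, and that those of one colour have disjoint closures.

We regard $J$ as a graph, in which two labels are adjacent if their closed balls meet. We write $J[j]$ for the set of labels of $J$ within distance $2^L$ of $j$.

Removing from $\HH^d$ the open half-spaces over the balls of $J$ leaves a compact polyhedron. This is the core of a block with all $m_j=0$, which is $R$-separated for every $R$. Thickening the colours $1,\dots,L$ in turn gives an $R$-separated block $P_J$ with all $m_j=m$.

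\begin{prop}\label{local}
The blocks $P_J$ can be chosen $\pi$-equivariantly so that:
\begin{enumerate}
\item if $\tau_i$ and $\tau_j$ are both positive at a point of $P_J$, then $i\in J[j]$;
\item if $J[j]=J'[j]$, then $P_J$ and $P_{J'}$ have the same germ along $\{\tau_j>0\}$.
\end{enumerate}
\end{prop}

In 2 we mean that the two germs are made of the same subsets of $\HH^d$ and of the same layers. The identifications are therefore compatible with one another.

\begin{proof}
We show that after $s$ steps both assertions hold with $2^s$ in place of $2^L$. This is clear for $s=0$.

Let $j$ have colour $s+1$. By induction, the germ along the $j$-facet depends only on $j$ and its $2^s$-neighbourhood. Only finitely many $J\in\mathcal A$ give this same neighbourhood. For each component of the facet we choose the lattice $\Gamma$ of Section \ref{thick} inside the adapted lattices of all these blocks at once, and we use the same layers in all of them. We make these choices on orbit representatives and transport them by $\pi$.

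On the new layers $\tau_i$ can be positive only if $i=j$ or $i$ is active, hence only if $i$ is within $2^s$ of $j$. Two such labels are within $2^{s+1}$ of each other, and the $2^s$-neighbourhood of $j$ lies in the $2^{s+1}$-neighbourhood of $i$. This proves both assertions for $s+1$.
\end{proof}

From now on $R\geq2$ and $m\geq20$. Along a path of length $\ell$ in $P_J$, each $\tau_j$ changes by at most $2+\ell/R$. Using the path metric of the core, define
$$t_j(p)=\tfrac1m\inf_{p'}\big(\tau_j(p')+\mathrm{dist}(p,p')\big).$$
Only points $p'$ within distance $4$ of $p$ matter. The function $t_j$ is $\frac1m$-Lipschitz, and
\begin{equation}\label{tt}
\tau_j-2\leq m\,t_j\leq\tau_j .
\end{equation}
Put $t=(t_j)$, $|t|=\max t_j$ and $I=(\frac14,\frac34)$. The set $P_J^\times=\{|t|\in I\}$ lies in the interior of the core, so it is a $G$-manifold. If $t_j(p)>\frac14$, then $\tau_j>0$ within distance $4$ of $p$. So the identifications of Proposition \ref{local} preserve $t$ near such a point.

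\section{The ambient manifold}\label{ambient}
Let $V=\HH^d/\Delta$, with $\Delta<G$ torsion-free and convex cocompact, or let $V$ be a finite union of such manifolds. Let $N$ be a union of components of its conformal boundary. Normal rays identify $N$ with part of the boundary of a smooth strictly convex compact core. We coorient this hypersurface towards infinity, and obtain a class $[N]\in\Omega_n(G)$. This section proves the following.

\begin{teo}\label{ends}
If $[N]=0$, one can obtain a complete $G$-manifold from $V$ by deleting an arbitrarily small neighbourhood of $N$ and attaching a compact piece.
\end{teo}

\subsection{A null-bordism with short leaves}
Let $X_0$ be a null-bordism of $N$, whose inward normal corresponds to the coorientation. We treat its components separately, so we assume it connected, with holonomy $\rho\colon\pi=\pi_1(X_0)\to G$. For $X\subset X_0$ we write $\widetilde X$ for the preimage of $X$ in the universal cover of $X_0$. Fix a Riemannian metric, and $\delta>0$ such that nontrivial deck transformations move every point by more than $20\delta$.

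The bundle $E$ is defined by an equivariant map $o\colon\widetilde X_0\to\HH^d$, which we are free to deform. Following geodesic rays identifies the unit sections of $E$ over $X$ with the equivariant maps $\theta\colon\widetilde X\to S^n$. Such a map gives a splitting $E\cong\theta^*TS^n\oplus\R$. A \emph{leaf} of $\theta$ is a component of one of its fibres.

\begin{prop}\label{leaves}
There are a manifold $X$, obtained from $X_0$ by removing finitely many disjoint open balls of diameter less than $\delta$, and a smooth equivariant map $\theta\colon\widetilde X\to S^n$, such that:
\begin{enumerate}
\item $\theta$ is the conformal developing map on $\widetilde N$, and is a diffeomorphism on each new boundary sphere of $\widetilde X$;
\item on a collar of $\partial X$ with inward coordinate $r$, the map $\theta$ does not depend on $r$, and after a homotopy the stable isomorphism is $d\theta\oplus\pm dr$, with sign $+$ along $N$;
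\item every leaf has diameter less than $\delta$.
\end{enumerate}
\end{prop}

\begin{proof}
Conditions 1 and 2 define $\theta$ near $N$. Extend it to a section $u$ of $E$ with nondegenerate zeros, and make $o$ constant near the zeros. Remove small balls $\{|u|<c\}$ and put $\theta=u/|u|$. Over each ball the stable isomorphism is homotopic to $du$, possibly composed with the reflection of a trivial summand. Along the boundary sphere $du$ is homotopic to $d\theta\oplus dr$, and a rotation transfers the reflection to the summand $dr$. So 1 and 2 hold.

Perturb $\theta$ away from the collar so that its critical points are discrete in each fibre. This is possible by multijet transversality, as the critical set of a generic map has dimension $n-1$. Put $\delta'=\delta/10$. The union of $\partial X$ and the critical set has a neighbourhood $O$ containing no connected subset of a fibre of diameter $\delta'$ or more. Otherwise a Hausdorff limit would give a nontrivial continuum in that union and in one fibre.

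Near $X\setminus O$ the fibres form a one-dimensional foliation. We choose finitely many small disjoint transverse discs $D$, each mapped by $\theta$ onto a round ball, and write $D'\subset D$ for the closed concentric disc of half the radius. We require that the leaf through any point outside $O$ meets some $D'$ within length $\delta'$ in both directions. To find the discs, cover $X\setminus O$ by the middle thirds of finitely many short flow boxes, and treat the boxes in turn. Each flow line of a box meets the earlier discs in a finite set, so in both outer thirds we can place across it a small disc that misses them. Finitely many of these suffice, and they can be put at distinct heights.

Thicken the discs to disjoint flow boxes $D\times[-1,1]$ of diameter less than $\delta'$, with $\theta(y,z)=y$ and $o$ constant. View $D$ as a small cap with centre $e$ in the unit sphere of $\R^d$. On the box we replace $\theta$ by $u/|u|$, where
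$$u(y,z)=y-\psi_1(y)\psi_2(z)\,e .$$
Here $\psi_1,\psi_2\geq0$ are bump functions, $\psi_1=1$ on $D'$, $\psi_2(0)=2$, and $1$ is a regular value of $\psi_2$. The zeros of $u$ are nondegenerate, and we remove balls around them as before.

The new map agrees with the old one on the boundary of the box. On $D\times\{0\}$ it takes no value in $D'$: points of $D'$ go to the opposite hemisphere, and the others get no closer to $e$. So two points outside the boxes lie on one new leaf only if they were joined inside an old leaf without crossing any $D'$. Such points are at most $2\delta'$ apart, and 3 follows.
\end{proof}

\subsection{Choosing the balls}
Let $d_x$ be the visual metric on $S^n$ from the point $o(x)$. Choose an invariant locally finite cover of $\widetilde X$ by compact sets $C_a$ of diameter less than $\delta$, and choose points $x_a\in C_a$ equivariantly. By Proposition \ref{leaves}(3) and compactness there is $\alpha_1>0$ with this property: a connected set which meets $C_a$, and whose image under $\theta$ lies in a $d_{x_a}$-ball of radius $\alpha_1$, stays within $2\delta$ of $C_a$.

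Let $\varepsilon>0$ be small. For each $a$ choose, equivariantly, a maximal $\varepsilon$-separated subset of $(S^n,d_{x_a})$. A \emph{label} is a pair $j=(a,c)$ with $c$ in this subset. Its ball $B_j$ is an equivariantly chosen rational ball lying between the balls of radius $\varepsilon$ and $2\varepsilon$ about $c$. We colour the labels invariantly, so that labels of one colour have their indices $a$ in one $\pi$-orbit, and have disjoint closed balls when their indices agree. This takes a number $L$ of colours \emph{independent of $\varepsilon$}.

For $j=(a,c)$, consider the preimage under $\theta$ of the open $\alpha_1$-ball about $c$. Let $U_j$ be the union of $C_a$ with those components of this preimage that meet $C_a$. For $x\in\widetilde X$, and for a boundary sphere $\Sigma$ of $\widetilde X$, put
$$J(x)=\{j: x\in U_j\},\qquad J(\Sigma)=\{j=(a,c):(\theta|_\Sigma)^{-1}(c)\in U_j\}.$$
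Membership in $U_j$ is constant along any path whose image stays within $\alpha_1$ of $c$. Hence there is $\alpha>0$, independent of $\varepsilon$, such that:
\begin{itemize}
\item[$(*)$] If $x'$ is close enough to $x$, then $J(x)$ and $J(x')$ contain the same labels among those whose balls come within $\alpha$ of $\theta(x)$. The same holds for $J(x)$ and $J(\Sigma)$ when $x\in\Sigma$.
\end{itemize}
The balls of each of these sets cover $S^n$. Since $U_j$ lies within $2\delta$ of $C_a$, none of the sets involves two distinct indices from one orbit. So they form a family $\mathcal A$ as in Section \ref{families}, and for any $m$ and $R$ we have the blocks $P_J$.

We need one more block. For each label $j=(a,c)$ and each point of $\widetilde N\cap U_j$ that maps to $c$, take the disc about that point which develops onto $B_j$. These discs descend to a finite cover of $N$. Near $x\in\widetilde N$ they correspond exactly to the balls of $J(x)$ near $\theta(x)$. Delete from $V$ the half-spaces over them, which form a small neighbourhood of $N$. For small $\varepsilon$, the $2^L$-neighbourhood of each disc is that of its label in some $J(x)$. So we can thicken the facets of what remains, colour by colour, with the layers chosen in Proposition \ref{local}. We call the result $P_N$, and define $t$ on it as before. Its core is compact apart from the other ends of $V$.

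Next we assign directions to the points of $P_J^\times$. For $j=(a,c)$, view $o_j=o(x_a)$ as a vector in the hyperboloid. Let $v_j$ be the light-like vector representing $c$ with $\langle v_j,o_j\rangle=-1$. If $t\neq0$ is a non-negative vector supported in some $J[j]$, let $\xi(t)\in S^n$ be the endpoint of the ray from $[\sum t_io_i]$ through $[\sum t_iv_i]$. In the Klein model centred at $o_j$, the first point stays in a fixed compact set and the second is within $O(\varepsilon)$ of $B_j$. So $\xi$ is continuous and equivariant, and $\xi(t)$ is within $O(\varepsilon)$ of all the balls of $J[j]$. We fix $\varepsilon$ so that this distance is less than $\alpha/4$.

By Proposition \ref{local}(1) and (\ref{tt}) we obtain proper maps
$$\beta\colon P_J^\times\to S^n\times I,\qquad \beta=(\xi(t),|t|).$$
By Proposition \ref{local}(2), two sets of labels related as in $(*)$ give the same manifold and the same map $\beta$ over the $\frac\alpha2$-ball about $\theta(x)$. The function $\xi$ does not depend on $m$ or $R$, which are still free.

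\subsection{Positive and negative pieces}
We coorient the boundary of a compact $d$-manifold immersed in $\R^d$ outwards.

\begin{prop}\label{slices}
Let $D$ be a $d$-disc, and let $g$ be an immersion into $\R^d$ of a bicollar of $\partial D$, whose differential extends stably over $D$. Give $\Phi=g|_{\partial D}$ either coorientation. Then there are compact $d$-manifolds $X^+$ and $X^-$ immersed in $\R^d$ such that $\partial X^-=\partial X^+\sqcup\Phi$ as cooriented immersed hypersurfaces.
\end{prop}

\begin{proof}
Call two closed cooriented immersed hypersurfaces equivalent if they become equal after adding boundaries. Two $C^1$-close hypersurfaces are equivalent, since each forms the boundary of a collar together with the same reversed parallel copy. It follows that the classes form a group, in which reversing the coorientation changes the sign. We must show that $\Phi$ is trivial in this group.

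Since $\pi_{d-1}(\mathrm{SO}(d+1))$ is in the stable range, Hirsch's theorem \cite{Hi} gives an immersion of $D$ in $\R^d\times[0,\infty)$ which is $\Phi\times[0,\varepsilon')$ near the boundary and has positive height elsewhere. Thicken it to a local diffeomorphism defined on $D\times(-1,1)$. The slice $T_c$ at height $c$ is a $d$-manifold immersed in $\R^d$, and the normal coordinate $T_c\to(-1,1)$ is proper. Any two of its regular levels cobound, so they define a single class $z(c)$. A regular level persists, and moves smoothly, when $c$ changes a little. So $z(c)$ is locally constant. Finally $z(0)=\pm[\Phi]$, and $z(c)=0$ for large $c$.
\end{proof}

\begin{prop}\label{immerse}
There are disjoint closed $d$-discs $D_i$ in the interior of $X$, with complement $X^\circ=X\setminus\bigcup\mathrm{int}\,D_i$, and an equivariant local diffeomorphism $h$ from a neighbourhood of $\widetilde{X^\circ}$ to $S^n\times I$, such that:
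\begin{enumerate}
\item $h=(\theta,\frac12\pm r)$ near $\partial X$, with the signs of Proposition \ref{leaves};
\item $h$ is as close to $(\theta,\frac12)$, and the discs are as small, as we wish;
\item for each $i$ there are compact $d$-manifolds $X_i^\pm$ immersed in $S^n\times I$ with $\partial X_i^-=\partial X_i^+\sqcup\partial D_i$.
\end{enumerate}
In 3, a chosen lift of $\partial D_i$ is immersed by $h$ and cooriented out of $X^\circ$.
\end{prop}

\begin{proof}
Triangulate $X$ finely. The pair $(\mathrm{O},\mathrm{O}(d))$ is $n$-connected. So near the $n$-skeleton the stable isomorphism is homotopic, relative to $\partial X$, to an isomorphism $TX\to\theta^*TS^n\oplus\R$. This is a formal local diffeomorphism for the flat bundle with fibre $S^n\times I$, and it is genuine near $\partial X$.

The relative holonomic approximation theorem \cite[Section 3.1]{EM} gives a genuine one, $h$, near the image of the skeleton under a $C^0$-small isotopy. It is $C^0$-close to the formal one, and its differential is homotopic to the given isomorphism. Take one disc $D_i$ in each deformed top simplex. Then $dh$ extends stably over $D_i$, and $h(\partial D_i)$ lies in a subset of $S^n\times I$ diffeomorphic to $\R^d$. Now apply Proposition \ref{slices}.
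\end{proof}

\subsection{Pulling back the blocks}
Given a local diffeomorphism $h\colon O\to S^n\times I$ and $J\in\mathcal A$, the \emph{pull-back}
$$O'=\{(x,p)\in O\times P_J^\times: h(x)=\beta(p)\}$$
is locally homeomorphic to $P_J^\times$. So it is a $G$-manifold, and its projection to $O$ is proper.

We apply this to $\widetilde{X^\circ}$, using the block $P_{J(x)}$ near each point $x$. The first component of $h$ is within $\alpha/4$ of $\theta$, so by $(*)$ the local pull-backs agree on overlaps. They are equivariant, and descend to a $G$-manifold which maps properly to the interior of a neighbourhood of $X^\circ$.

We also extend each $X_i^\pm$ by an open collar, and pull it back using the single block $P_{J(x_i)}$, where $x_i$ lies in the chosen lift of $D_i$. Since $D_i$ is small, the pull-backs coming from $X^\circ$ and from $X_i^-$ agree over a bicollar of $\partial D_i$.

All choices so far are independent of $m$ and $R$. We now fix $R=3R_0(2^L)$, with $R_0$ as in Proposition \ref{convex}.

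\begin{prop}\label{negative}
Let $O$ be the open extension of $X_i^-$, and let $K\subset O$ be compact. If $m$ is large, the preimage $K'\subset O'$ of $K$ embeds in a closed, possibly disconnected, $G$-manifold.
\end{prop}

\begin{proof}
The map $\beta$ is a uniformly continuous function of $t$ alone. So there are $\varepsilon_1>0$ and a compact set $K_1\subset O$, both independent of $m$, with the following property. Consider a path in the block which starts at the image of a point of $K'$, and along which $t$ varies by less than $\varepsilon_1$. Then it lifts from that point to a path in $O'$ lying over $K_1$.

The walls of level greater than $1$ cut $O'$ into chambers. Let $A$ be the union of the closed chambers that meet $K'$. By (\ref{tt}), $t$ varies by at most $4/m$ on a closed chamber. It varies by at most $R_0/m$ along a path of length $R_0$. So if $(4+R_0)/m<\varepsilon_1$, then $A$ is compact, and the exponential map at each point of $A$ is defined up to radius $R_0$.

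The block is $R$-separated, so such a ball meets at most one wall of each colour with level greater than $1$. The preimage of $A$ in the ball is therefore a union of at most $2^L$ convex sets. By Proposition \ref{convex}, each component of the $1$-neighbourhood of $A$ embeds in a convex cocompact manifold with the same holonomy group. This group lies in the holonomy group of a component of the block, hence in an arithmetic lattice. We conclude by Theorem \ref{sep} and Scott's criterion.
\end{proof}

\subsection{Gluing the pieces}
\begin{proof}[Proof of Theorem \ref{ends}]
For each component $\Psi$ of $\partial X^\circ$ or of some $\partial X_i^+$, fix a thin open bicollar. If $\Psi\subset\partial X$, take an open inner collar instead. Choose $m$ so that Proposition \ref{negative} applies to every $X_i^-$ together with the closures of these bicollars.

On the pull-back of each collar, the collar coordinate is proper. A regular level of a smooth approximation to it is a compact hypersurface $\Psi'$ separating the two ends. Cutting along these hypersurfaces gives compact $G$-manifolds $W^\circ$ and $W_i^\pm$, lying over $X^\circ$ and $X_i^\pm$. As germs of cooriented hypersurfaces,
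$$\partial W_i^-=\partial W_i^+\sqcup(\partial D_i)'.$$
We now fill the three kinds of boundary of $W^\circ$.

\emph{The discs.} Embed $W_i^-$ in a closed $G$-manifold $Y_i$. The complement $Y_i\setminus\mathrm{int}\,W_i^-$ lies on the outer side of both $\partial W_i^+$ and $(\partial D_i)'$. We glue it to $W_i^+$ along the first and to $W^\circ$ along the second.

\emph{The spheres.} Let $\Sigma$ be one of the new boundary spheres of $X$. By $(*)$ and Proposition \ref{immerse}(1), the pull-back of its collar is the subset of $P_{J(\Sigma)}$ where $|t|$ lies in a short interval. So $\Sigma'$ bounds a compact manifold $Q\subset P_{J(\Sigma)}$ on the side of smaller $|t|$. If the sign at $\Sigma$ is $+$, then $W^\circ$ lies on the other side, and we glue in $Q$. If the sign is $-$, we embed $P_{J(\Sigma)}$ in a closed $G$-manifold by Proposition \ref{refine}, and glue in the complement of $Q$.

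\emph{The ends.} In the same way $N'$ is a hypersurface in $P_N$, with $W^\circ$ on the side of larger $|t|$. We glue in the part of $P_N$ on the other side. It contains all of $V$ except the deleted half-spaces.

The result is a $G$-manifold without boundary. Outside a compact set it agrees with the other ends of $V$, so it is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A compact $G$-manifold bounded by $M$ is in particular a null-bordism. Conversely, apply Theorem \ref{ends} to $V=M\times\R$ and $N=M\times\{+\infty\}$, whose class is $[M]$. The part of the resulting manifold on the positive side of $M\times\{0\}$ is compact, and its boundary is $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lattice}]
Let $N$ be the whole conformal boundary. The convex core shows that $[N]=0$. So Theorem \ref{ends} gives a closed $G$-manifold containing any prescribed compact subset of $\HH^d/\Delta$. If this subset contains the convex core, the holonomy group of the corresponding component is a cocompact lattice containing $\Delta$.
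\end{proof}

\section{The boundary manifold and its $\eta$-invariant}\label{three}
In this section $n=3$ and $G=\mathrm{SO}^+(q,k)$. For a homomorphism $H\to G$, define $\Omega_3(H)$ using flat $H$-bundles. Conjugate homomorphisms induce the same map $\Omega_3(H)\to\Omega_3(G)$. In total degree $3$, the Atiyah--Hirzebruch spectral sequence has the terms
$$E^2_{3,0}=H_3(H;\Z),\quad E^2_{2,1}=H_2(H;\Z/2),\quad E^2_{1,2}=H_1(H;\Z/2),\quad E^2_{0,3}=\Z/24 .$$
The differentials $d_2$ leaving the two bottom rows are dual to $x\mapsto \mathrm{Sq}^2x+w_2(E)x$, after reduction mod $2$ for the bottom row \cite{Te}.

\subsection{Secondary invariants}
Let $N$ be a closed $3$-manifold with a formal structure. A section of its $\HH^4$-bundle gives a metric connection on $E$. Choose a compact oriented $4$-manifold $U$ bounded by $N$, with an extension of $E$ and of its stable isomorphism with the tangent bundle. For instance one can take $E=TU$, since over $N$ the isomorphism destabilizes. Extend the connection, and integrate the Euler and Pontryagin forms:
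$$\hat e=\int_U e(E),\qquad \hat\sigma=\frac13\int_U p_1(E).$$
For closed $U$ these are the Euler number of $E$ and the signature of $U$, and both are congruent to $\chi(U)$ mod $2$. Using $S^4$ and $\mathbb{CP}^2$, we see that their values fill the lattice $\Pi=\{(x,y)\in\Z^2: x\equiv y \bmod 2\}$. So $(\hat e,\hat\sigma)\in\R^2/\Pi$ does not depend on $U$.

The Pontryagin form of $\HH^4$ vanishes, so $\hat\sigma$ defines a homomorphism $\Omega_3(G)\to\R/\Z$. The Euler form is a multiple of the volume form. So if $H$ preserves a hyperplane or a point, and we use sections with values there, we get a homomorphism
$$(\hat e,\hat\sigma)\colon\Omega_3(H)\to\R^2/\Pi .$$
For a totally geodesic $M$, the Gauss--Bonnet and Atiyah--Patodi--Singer \cite{APS} formulae give
\begin{equation}\label{eta}
(\hat e,\hat\sigma)(M)=\big(\chi(U),\ \mathrm{sign}(U)+\eta(M)\big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{virtual}]
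Take the form $f$ of the given manifold to be diagonal, and put $q=f\oplus\langle1\rangle$. Let $\Gamma_0<\mathrm{SO}^+(f,k)$ be a torsion-free principal congruence subgroup. It is normalized by a coordinate reflection $r$, and $(r,-1)$ lies in $G$. So the fundamental class of $\HH^3/\Gamma_0$ equals its own negative in $H_3(G;\Z)$. The other terms of the spectral sequence are torsion. Hence the finitely generated group $\Omega_3(\Gamma_0)$ has finite image in $\Omega_3(G)$, say of order $\nu$.

Closed hyperbolic $3$-manifold groups are good in the sense of Serre \cite{AFW}. So there are finite-index subgroups $\Gamma_2<\Gamma_1<\Gamma_0$ such that both inclusions vanish on $H_1$ and $H_2$ with $\Z/2$ coefficients. A class in $\Omega_3(\Gamma_2)$ with trivial image in $H_3(\Gamma_2;\Z)$ then maps into the image of $\Z/24$ in $\Omega_3(\Gamma_0)$.

Let $M_*$ be a common cover of the given manifold and of $M_2=\HH^3/\Gamma_2$, with degree over $M_2$ divisible by $\nu$. It exists because these manifolds have covers with $b_1>0$. Let $M$ cover $M_*$, with degree $\ell$ over $M_2$. Then $[M]=[M]-\ell[M_2]$ in $\Omega_3(G)$, so $[M]$ lies in the image of $\Z/24$.

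On a generator of $\Z/24$ we have $\hat\sigma=\pm\frac23$, so $3\eta(M)\in\Z$ by (\ref{eta}). If $\eta(M)\in\Z$, then $8[M]=0$ and Theorem \ref{main} applies. Conversely, if eight copies bound, then $8\eta(M)\in\Z$ by \cite{LR1}, and so $\eta(M)\in\Z$.
\end{proof}

\subsection{The dodecahedron}
Let $k=\Q(\sqrt5)$, let $\varphi$ be the golden ratio, and let $q=\langle1,1,1,1,-\varphi\rangle$. Call a $k$-rational point of $\HH^4$ \emph{standard} if its orthogonal complement is isometric to $\langle1,1,1,1\rangle$. By Witt's theorem $G$ is transitive on standard points.

Let $2I$ be the binary icosahedral group. Left and right multiplication of quaternions embeds $K=(2I\times2I)/\{\pm1\}$ in $\mathrm{SO}(4,k)$, the stabilizer of a standard point. The group $K$ contains all diagonal matrices of $\mathrm{SO}(4)$.

\begin{prop}\label{finite}
A class in $\Omega_3(K)$ on which $\hat e$ and $\hat\sigma$ are integers vanishes in $\Omega_3(G)$.
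\end{prop}

\begin{proof}
The fibre of $BK\to B\mathrm{SO}(4)$ is a product of two Poincar\'e homology spheres. So the homology of the pair $(B\mathrm{SO}(4),BK)$ vanishes below degree $4$, and is $\Z^2$ in degree $4$. The relative bordism group of the fillings $U$ is therefore also $\Z^2$. The classes $e$ and $p_1$ span the rational cohomology of the pair in degree $4$, so their integrals detect this group. Dividing by the closed manifolds, we find that $(\hat e,\hat\sigma)\colon\Omega_3(K)\to\R^2/\Pi$ is injective.

Let $x\in\Omega_3(K)$ be the class of the link $\mathbb{RP}^3$ of the cone point of $\R^4/\{\pm1\}$. Fill it with the tangent disc bundle of $S^2$, keeping the flat cone metric near the boundary. We get $\hat e(x)=\pm(2-\frac12)$ and $\hat\sigma(x)=\pm1$. So $x$ has order $4$, and $2x$ represents the nontrivial element of $\Z^2/\Pi$. It remains to show that $2x$ vanishes in $\Omega_3(G)$.

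The central involution of the Davis $4$-manifold has exactly $122$ fixed points \cite[Section 4.1]{FP}. They are the images of the centre, the vertices, the facet centres and the edge midpoints of the $120$-cell. The quotient orbifold has holonomy in the rotation subgroup of the Coxeter group $[5,3,3,5]$, whose unit normals span the form $\langle1,1,1,1,-\sqrt5\rangle$ over $k$. At each fixed point the mirrors have type $H_4$ or $H_3\times A_1$, and in both cases their unit normals span $\langle1,1,1,1\rangle$.

The number $\varphi/\sqrt5$ is totally positive, hence a sum of four squares in $k$. So scaling by it preserves the form $\langle1,1,1,1\rangle$, and turns the form of the Coxeter group into $q$. Thus the orbifold has holonomy in $G$, and its singular points are standard. Removing small neighbourhoods of them shows that $122x=0$ in $\Omega_3(G)$. As $4x=0$, we get $2x=0$.
\end{proof}

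Let $\mathcal D$ be the reflection group of the right-angled dodecahedron, with generators $r_1,\dots,r_{12}$. The unit normals of distinct faces have inner products $0$, $-\varphi$ or $-\varphi^2$, and they span $f=\langle1,1,1,-\varphi\rangle$. We embed $\mathcal D$ in $G$ by $g\mapsto(g,\det g)$. The stabilizer $\mathcal D_v\cong(\Z/2)^3$ of a vertex becomes the diagonal group at a standard point, so it is conjugate in $G$ to a subgroup of $K$.

\begin{prop}\label{vertices}
The group $\Omega_3(\mathcal D)$ is generated by the images of the groups $\Omega_3(\mathcal D_v)$.
\end{prop}

\begin{proof}
The space $B\mathcal D$ is the union of the coordinate subproducts $B\mathcal D_v$ of $(\mathbb{RP}^\infty)^{12}$. Its cellular chain complex splits according to the coordinates involved. So its homology, with any coefficients, is generated by that of the groups $\mathcal D_v$.

Each $r_i$ acts on $\HH^4$ as a half-turn, so $w_2(E)\neq0$ on $\langle r_i\rangle$. For this subgroup the differentials $d_2$ leaving $E_{3,0}$, $E_{2,1}$ and $E_{3,1}$ are isomorphisms of groups of order $2$. Let $z_i\in E^2_{3,0}$ and $y_i\in E^2_{2,1}$ be the generators. By naturality, $E^3_{1,2}=E^3_{0,2}=0$ for $\mathcal D$ and for each $\mathcal D_v$. In particular the $d_2$-cycles of total degree $3$ are permanent. The term $E_{0,3}$ comes from the trivial group. So it suffices to write each $d_2$-cycle in $E^2_{3,0}$ or $E^2_{2,1}$ as a sum of $d_2$-cycles of vertex groups.

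Write a cycle in $E^2_{3,0}$ as a sum of classes from vertex groups, and correct each of them by some of the $z_i$ to make it a cycle. The remainder is a cycle $\sum n_iz_i$. It is zero, because the elements $d_2z_i$ form a basis of $H_1(\mathcal D;\Z/2)$.

Do the same for a cycle in $E^2_{2,1}$. The remainder is now a sum of an even number of the $y_i$. So it is a sum of cycles $y_i+y_j$ for adjacent faces, and these come from vertex groups.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dodeca}]
The condition is necessary by \cite{LR1}. Suppose that $\eta(M)\in\Z$. The class $[M]$ comes from $\Omega_3(\mathcal D)$, where $\hat e$ and $\hat\sigma$ take integer values on it by (\ref{eta}). By Proposition \ref{vertices} it is a sum of classes from vertex groups. Conjugating these groups into $K$ changes neither the invariants nor the images in $\Omega_3(G)$. So $[M]$ is the image of a class in $\Omega_3(K)$ with integral invariants. By Proposition \ref{finite} we have $[M]=0$, and by Theorem \ref{main} the manifold $M$ bounds geometrically.
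\end{proof}

\end{document}
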